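\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\I}{\mathcal I}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Localization of proper holomorphic maps and a local Royden theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Royden's theorem is local at the boundary. Consider a holomorphic map of bounded multiplicity between Teichm\"uller spaces of the same dimension $d\geq2$, defined only near one point of the Bers boundary. If it sends that piece of boundary to infinity, then it is the restriction of a global biholomorphism. For closed surfaces of genus at least three, the same holds at every local peak point of every bounded realization. The main tool is a localization theorem for proper maps which needs no boundary regularity. As an application, every local biholomorphism of the character variety which preserves quasi-Fuchsian space near a boundary point is induced by a homeomorphism of the surface.
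\end{abstract}

\maketitle

\section{Introduction}

\noindent In the complex plane, an arc of the unit circle has an infinite-dimensional family of local conformal symmetries. In $\C^d$, $d\geq2$, the theorem of Poincar\'e and H.~Alexander \cite{Al} says that a local biholomorphism which preserves a piece of the sphere extends to an automorphism of the ball. For maps defined on one side only, F.~Forstneri\v c and J.-P.~Rosay \cite{FR} obtained local boundary extension by localizing the Kobayashi metric. J.~Liu and H.~Wang \cite{LW} carried this localization over to log-type convex boundary points. They also showed that no \emph{bounded realization} of the Teichm\"uller space $\T_{g,n}$ (a bounded domain biholomorphic to it) has such a point.

The latter result belongs to a series of obstructions to convexity \cite{Ma,GS,KLW,LPW}, and every locally convex boundary point has now been excluded \cite{NC}. So the usual local theory does not apply to Teichm\"uller space. On the other hand, its known rigidity properties are global. The theorem of H.~L.~Royden \cite{Ro,EK} on biholomorphisms, and its extensions to isometric embeddings \cite{BS} and quasi-isometries \cite{EMR}, concern maps defined on the whole space.

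The purpose of this article is to show that an arbitrarily small piece of the boundary is already rigid. Throughout, $\T=\T_{g,n}$ and $\T'$ are Teichm\"uller spaces of the same dimension $d=3g-3+n\geq2$.

\begin{defn}
Let $\Omega\subset\C^d$ be a bounded domain, $U\subset\C^d$ an open set meeting $\partial\Omega$, and $M$ a complex manifold of dimension $d$. A holomorphic map $f:\Omega\cap U\to M$ is \emph{locally proper} if

(1) $f(z_j)$ leaves every compact set whenever $z_j$ tends to a point of $\partial\Omega\cap U$;

(2) there is $m$ such that every fibre of $f$ has at most $m$ points.
\end{defn}

Restrictions of proper maps are locally proper, and so are injective maps satisfying (1). Nothing is assumed about continuity up to the boundary, or about the behaviour of $f$ near $\Omega\cap\partial U$.

\begin{thm}\label{main}
Let $\B\subset\C^d$ be the image of a Bers embedding of $\T$, let $U$ be an open set meeting $\partial\B$, and let $W$ be a domain with $\B\cap U\subset W\subset\B$. If a holomorphic map $f:W\to\T'$ is locally proper on $\B\cap U$, then $f$ extends to a biholomorphism of $\B$ onto $\T'$.
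\end{thm}

In particular, for closed surfaces $f$ is a mapping class. In genus at least three the Bers embedding can be replaced by any other. Recall that $p\in\partial\Omega$ is a \emph{local peak point} if, for some neighbourhood $V$ of $p$, a function continuous on $\overline\Omega\cap V$ and holomorphic on $\Omega\cap V$ equals $1$ at $p$ and has modulus less than $1$ elsewhere. Every bounded domain has such points.

\begin{thm}\label{any}
Let $\Omega$ be any bounded realization of $\T_{g,0}$, $g\geq3$, let $U$ be a neighbourhood of a local peak point, and let $W$ be a domain with $\Omega\cap U\subset W\subset\Omega$. If a holomorphic map $f:W\to\T'$ is locally proper on $\Omega\cap U$, then $f$ extends to a biholomorphism of $\Omega$ onto $\T'$.
\end{thm}

Both results rest on Theorem \ref{loc}, which says that suitable rescalings of a locally proper map converge to a globally proper one. The method also applies to other targets.

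\begin{cor}\label{targets}
Let $\Omega$ be a bounded realization of $\T$ and $U$ a neighbourhood of a local peak point, or of any boundary point if $\Omega=\B$. Then there is no locally proper map from $\Omega\cap U$ to a bounded domain with cocompact automorphism group. If $n=0$, there is none to a bounded convex domain.
\end{cor}

Our application concerns Kleinian groups. Let $S$ be a closed oriented surface of genus at least two. Let $\X$ be the complex manifold of conjugacy classes of non-elementary representations $\pi_1(S)\to PSL_2(\C)$, and $QF\subset\X$ the quasi-Fuchsian space.

\begin{thm}\label{qf}
Let $\psi:U\to U'$ be a biholomorphism between connected open subsets of $\X$. If $U$ meets $\partial QF$ and $\psi(QF\cap U)=QF\cap U'$, then $\psi$ is induced by a homeomorphism of $S$.
\end{thm}

This may be compared with the classification of the global algebraic automorphisms of the $SL_2(\C)$ character variety by J.~March\'e and C.-L.~Simon \cite{MS}, and with the study of local symmetries of Julia sets in \cite{DFG}.

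Several ideas below come from earlier work. Rescaling goes back to S.~Pinchuk and S.~Frankel \cite{Fr}, and it was applied to Teichm\"uller space in \cite{GS,LW}. Identifying holomorphic discs through their degenerate boundary values is the method of Y.~Imayoshi and H.~Shiga \cite{IS}. In Section 5 we use the twisting sequences of S.~Kerckhoff and W.~Thurston \cite{KT} and the coordinates of B.~Maskit and I.~Kra \cite{Kra}.

\begin{rmk}
We do not know whether the bound on the multiplicity can be dropped, or whether Theorem \ref{any} holds for all $(g,n)$ and at all boundary points.
\end{rmk}

\section{Preliminaries}

\subsection{Notations}\

(1) $\D$ is the unit disc and $\mathbb B$ is the unit ball of $\C^d$. The Kobayashi distance is denoted by $K$, and its balls by $B(z,R)$. On $\T$ it is the Teichm\"uller distance.

(2) $\Mod$ is the mapping class group. Since $d\geq2$, its image has finite index in $\Aut(\T)$, and is all of $\Aut(\T)$ for closed surfaces \cite{Ro,EK}. Thus $\Aut(\T)$ is countable and acts properly discontinuously.

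(3) A subset of $\T$ is \emph{thick} if the systole is bounded below on it. Equivalently, it lies in the $\Mod$-orbit of a compact set.

(4) An open set $D\subset\D$ is \emph{full at} $\theta\in\partial\D$ if it contains a truncated Stolz angle of every aperture at $\theta$. We use the local theorems of Fatou and Privalov \cite[Ch.~XIV]{Zy} in the following form. If $D$ is full at each point of a measurable set $E$, then a bounded holomorphic function on $D$ has nontangential limits almost everywhere on $E$. If $D$ is connected and the function is not identically zero, then almost all of these limits are nonzero.

\subsection{Squeezing and limits}
Let $0<s<1$. A connected complex manifold $M$ is \emph{$s$-squeezing} if for each $x\in M$ there is an injective holomorphic map $\beta_x:M\to\mathbb B$ with $\beta_x(x)=0$ and $\beta_x(M)\supset s\mathbb B$. Such a manifold is complete hyperbolic. Teichm\"uller spaces, bounded domains with cocompact automorphism group and bounded convex domains are $s$-squeezing for some $s$ \cite{Ye,KZ}. We include a proof of the following standard compactness property.

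\begin{lemma}\label{limit}
Let $M_j$ be $s$-squeezing, let $x_j\in M_j$, and identify $M_j$ with $\beta_{x_j}(M_j)$. After passing to a subsequence, there is an $s$-squeezing domain $M_\infty\ni0$ such that:

(1) each compact subset of $M_\infty$ lies in $M_j$ for large $j$, and $K_{M_j}\to K_{M_\infty}$ locally uniformly;

(2) for each $R$, the balls $B_{M_j}(0,R)$ lie in a fixed compact subset of $M_\infty$ for large $j$.
\end{lemma}

\begin{proof}
We claim that if $y_j\in B_{M_j}(0,R)$, then every limit of $\beta_{y_j}^{-1}|_{s\mathbb B}$ is injective. This is clear for $y_j=0$. Suppose that it holds for $y_j$, and let $K(y_j,y_j')<s/2$. Then $M_j$ contains a Euclidean ball of fixed radius about $y_j$, so the derivative of $\beta_{y'_j}$ at $y_j$ is bounded. Hence the Jacobian of $\beta_{y'_j}^{-1}$ is bounded below at a point of $\frac s2\mathbb B$, and Hurwitz's theorem gives the assertion for $y_j'$. The claim follows in finitely many steps.

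Assume that the closed balls of each integer radius about $0$ converge in the Hausdorff sense, and let $M_\infty$ be the union of the limits. By the claim, $B_{M_j}(0,R+1)$ contains a Euclidean neighbourhood of $B_{M_j}(0,R)$ of width independent of $j$. So $M_\infty$ is a domain, and (2) and the first part of (1) hold. Consequently, discs in $M_j$ centred in a fixed compact subset of $M_\infty$ subconverge to discs in $M_\infty$, and slightly shrunken discs in $M_\infty$ lie in $M_j$. This gives the convergence of the infinitesimal metrics and, by (2), of the distances. The limits of the maps $\beta_{y_j}$ show that $M_\infty$ is $s$-squeezing.
\end{proof}

We write $M_\infty=\lim(M_j,x_j)$. If $M_j=M$ for all $j$, any manifold biholomorphic to $M_\infty$ is called a \emph{limit of $M$}. By Montel's theorem, biholomorphisms between the terms of two convergent sequences subconverge to a biholomorphism of the limits, provided that they respect the base points up to bounded distance. It is enough that these maps and their inverses be defined on balls whose radii tend to infinity. A diagonal choice therefore shows that a limit of a limit of $M$ is a limit of $M$.

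We call $\lim(\T',w_j)$ a \emph{thin limit} if the systole of $w_j$ tends to zero.

\begin{lemma}\label{thin}
A limit of $\T'$ is either thin or biholomorphic to $\T'$. A thin limit has uncountable automorphism group, and all of its limits are thin limits of $\T'$.
\end{lemma}

\begin{proof}
A thick sequence can be moved into a compact set by mapping classes, which gives the first assertion. Suppose that the systole of $w_j$ tends to zero. The Dehn twist about the shortest curve moves $w_j$ by a distance tending to zero, and its orbit is unbounded. So for each $r>0$, suitable powers of these twists move $w_j$ by $r+o(1)$. They subconverge to an automorphism which moves $0$ by exactly $r$. Finally, the systole tends to zero uniformly on $B(w_j,R)$ for each $R$, so the diagonal sequence above can be chosen with systole tending to zero.
\end{proof}

\subsection{The Bers boundary}
Let $b:\T\to\B$ be a Bers embedding. By S.~Krushkal \cite{Kr}, $\B$ is hyperconvex. Thus there is a continuous function $u$ on $\overline\B$ which is negative and plurisubharmonic on $\B$ and zero on $\partial\B$.

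The curve graph is Gromov hyperbolic. The map from $\T$ which assigns a shortest curve is coarsely Lipschitz, and it sends Teichm\"uller geodesics to uniform unparametrized quasi-geodesics \cite{MM}. The Gromov boundary is the space $\mathcal{EL}$ of ending laminations \cite{Kl}. For $Y_j\in\T$ and $\lambda\in\mathcal{EL}$, we write $Y_j\to\lambda$ if the shortest curves of $Y_j$ converge to $\lambda$.

We write $(X,Y)$ for the quasi-Fuchsian group with conformal boundaries $X$ and $Y$. A Bers embedding is obtained by fixing $X$. The next statement combines Thurston's double limit theorem, the Ending Lamination Theorem \cite{BCM} and the continuity of end invariants; see \cite[Theorem 1.1]{BBCM}, \cite{AL} and \cite[\S6]{LS}.

\begin{thm}\label{elt}
The points of the closure of quasi-Fuchsian space without accidental parabolics correspond bijectively to the pairs $(\nu^-,\nu^+)$ in which each entry is a marked Riemann surface or an ending lamination, the two entries not being the same lamination. Moreover, $(X_j,Y_j)\to(\nu^-,\nu^+)$ if and only if $X_j\to\nu^-$ and $Y_j\to\nu^+$.
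\end{thm}

In particular, each $\lambda\in\mathcal{EL}$ gives a point $b_\lambda\in\partial\B$, and $b(Y_j)\to b_\lambda$ if and only if $Y_j\to\lambda$. Hence $\overline\B$ and the curve graph define the same \emph{neighbourhoods of $\lambda$} in $\T$. Convergence to $\lambda$ is preserved under bounded perturbations and is equivariant under $\Mod$.

\begin{lemma}\label{bers}
(1) No nonempty open subset of $\partial\B$ is covered by countably many local complex hypersurfaces. In particular, the points $b_\lambda$ are dense in $\partial\B$.

(2) Each $\lambda\in\mathcal{EL}$ has arbitrarily small connected open neighbourhoods in $\T$.

(3) Let $z_t$ be a unit speed Teichm\"uller ray whose vertical foliation is arational, with support $\lambda$. Each neighbourhood of $\lambda$ contains $B(z_t,t-C)$ for some $C$ and all $t>C$.
\end{lemma}

\begin{proof}
(1) Otherwise, by Baire's theorem, there is a ball $V$ meeting $\partial\B$ such that $\partial\B\cap V$ lies in a closed hypersurface $H$ of $V$. The connected set $V\setminus H$ then lies in $\B$. So $u$ is plurisubharmonic on $V$ and has an interior maximum, which is impossible. For the last assertion, use the hypersurfaces $\operatorname{tr}^2\alpha=4$ with $\alpha$ non-peripheral.

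(2) By hyperbolicity, the geodesic between two points sufficiently near $\lambda$ stays in any prescribed open neighbourhood of $\lambda$. So one component of that neighbourhood is again a neighbourhood.

(3) Let $\mu$ be the vertical foliation, normalized by $\operatorname{Ext}_{z_t}(\mu)=e^{-2t}$. Then $\operatorname{Ext}(\mu)\leq e^{-2C}$ on $B(z_t,t-C)$. It suffices to check that $\operatorname{Ext}_{Y_j}(\mu)\to0$ implies $Y_j\to\lambda$. The shortest curve $\alpha_j$ of $Y_j$ has bounded extremal length, so
$$i(\alpha_j,\mu)^2\leq\operatorname{Ext}_{Y_j}(\alpha_j)\operatorname{Ext}_{Y_j}(\mu)\to0.$$
Thus every projective limit of $\alpha_j$ has support $\lambda$, and $\alpha_j\to\lambda$ by \cite{Kl}.
\end{proof}

\subsection{Lattice discs}
A \emph{lattice disc} is a nonconstant holomorphic map $\iota:\D\to\T$ which is equivariant for a homomorphism from a torsion-free lattice $\Gamma\subset\Aut(\D)$ to $\Mod$. It is \emph{cocompact} if $\Gamma$ is. We use two sources of such discs.

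(a) Given $z,o\in\T$, some lattice disc passes through $z$ and meets $\Mod\cdot o$. Indeed, take an irreducible algebraic curve through their images in moduli space, pull it back to a finite manifold cover, normalize and lift. If $n=0$ and $g\geq3$, the disc can be chosen cocompact, because the boundary of the Satake compactification has codimension at least two \cite[Ch.~2]{HM}.

(b) The Teichm\"uller discs of square-tiled half-translation surfaces are isometrically embedded lattice discs, and they pass through a dense subset of $\T$. We call them \emph{Veech discs}.

For each lattice disc, remove from $\D$ a $\Gamma$-invariant family of open horodiscs with disjoint closures, one at each cusp. Call the remainder $\D_0$. Then $\iota(\D_0)$ is thick. If $\theta\in\partial\D$ is not a cusp, the radius to $\theta$ meets $\D_0$ arbitrarily near $\theta$. Let $c_\theta$ be the path in $\D_0$ obtained from a tail of this radius by replacing each crossing of a horodisc with the bounded horocyclic arc with the same endpoints.

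\begin{lemma}\label{detour}
For almost every $\theta$, the path $\iota\circ c_\theta$ converges to some $\lambda(\theta)\in\mathcal{EL}$.
\end{lemma}

\begin{proof}
The map $b\circ\iota$ has nontangential limits almost everywhere. The diameter of $\iota(B(\zeta,1))$ is bounded below for $\zeta\in\D_0$, so almost all of these limits lie on $\partial\B$. For non-peripheral $\alpha$, the function $\operatorname{tr}^2\alpha-4$ is bounded and nonzero along $\iota$, so its limits are nonzero almost everywhere. By Theorem \ref{elt}, the image of almost every radius converges to an ending lamination.

A parabolic element of $\Gamma$ is sent to a mapping class with translation distance zero. This class is not pseudo-Anosov, so it has bounded orbits in the curve graph. There are finitely many cusps modulo $\Gamma$. Hence the images of the horocycles have uniformly bounded diameter in the curve graph, and the detours do not change the limit.
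\end{proof}

\section{Localization of proper holomorphic maps}

\noindent In this section $\T$ is identified with a bounded realization $\Omega$.

\begin{defn}
A \emph{cap} is a pair $(U,\varphi)$, where $U\subset\C^d$ is open and $\varphi$ is holomorphic on $\Omega\cap U$, such that $\sup|\varphi|=1$ and
$$A=\{z\in\Omega\cap U:|\varphi(z)|\geq1/2\}$$
is relatively compact in $U$.
\end{defn}

The set $A$ is closed in $\Omega$, and a locally proper map on $\Omega\cap U$ restricts to a proper map on $A$. We allow the trivial cap $(\C^d,1)$. A high power of a local peak function gives a cap in any small ball about the peak point.

\begin{lemma}\label{cap}
If $\Omega=\B$, every open set $U$ meeting $\partial\B$ carries a cap $(U,\varphi)$ such that $\varphi$ is holomorphic on $\T$ and has a limit at each $\lambda\in\mathcal{EL}$.
\end{lemma}

\begin{proof}
Choose an open set $U_1\Subset U$ meeting $\partial\B$. Fixed points of pseudo-Anosov classes are dense in $\mathcal{EL}$. By Lemma \ref{bers}(1), there is such a class $\gamma$ whose repelling lamination satisfies $b_{\lambda^-}\in U_1$. By north--south dynamics on the curve graph, $b\circ\gamma^N\to b_{\lambda^+}$ uniformly outside $U_1$. Choose a linear functional $\ell$ with $\sup_{v\in\B}|\ell(v-b_{\lambda^+})|=1$. Then $\varphi=\ell(b\circ\gamma^N-b_{\lambda^+})$ has the required properties for large $N$.
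\end{proof}

\begin{thm}\label{loc}
Let $(U,\varphi)$ be a cap, let $M$ be $s$-squeezing, and let $f:\Omega\cap U\to M$ be locally proper. Suppose that $z_j=\gamma_j(y_j)$, where $\gamma_j\in\Mod$ and $y_j\to y\in\T$, and that $|\varphi(z_j)|\to1$. Then a subsequence of $f\circ\gamma_j$ converges locally uniformly on $\T$ to a proper holomorphic map
$$F:\T\to M_\infty=\lim(M,f(z_j)).$$
\end{thm}

We call $F$ a \emph{rescaling of $f$ along $z_j$}. It is not clear in advance that $F$ is even nonconstant. The idea is to follow the fibres of $f\circ\gamma_j$, with weights which suppress the points that escape through $\partial U$.

\begin{proof}
We pass to subsequences without comment.

\emph{Step 1: the limit map.} Let $\varphi_j$ be the multiple of $\varphi\circ\gamma_j$ by a unimodular constant for which $\varphi_j(y_j)>0$. We may assume that $\gamma_j\to\gamma_\infty:\Omega\to\overline\Omega$. Then $\gamma_\infty(y)\in\overline A\subset U$. Let $O$ be the component of $\gamma_\infty^{-1}(U)$ containing $y$. By the maximum principle, $\varphi_j\to1$ locally uniformly on $O$. Hence $\gamma_\infty(O)\subset\overline A$, so $O$ is closed and $O=\Omega$.

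Thus $F_j=f\circ\gamma_j$ is defined on any given compact set for large $j$. By Lemma \ref{limit} and the distance decreasing property, $F_j$ converges to a holomorphic map $F:\T\to M_\infty$. Choose $N_j\to\infty$ so slowly that $\varphi_j(y_j)^{N_j}\to1$. Again by the maximum principle, $\varphi_j^{N_j}\to1$ locally uniformly.

\emph{Step 2: weighted fibres.} Scale the Bers embedding so that $|b|<1/2$. Let $\chi:\mathbb R\to[0,1]$ be smooth, with $\chi(t)=0$ for $t\leq2/3$ and $\chi(t)=1$ for $t\geq3/4$. On the domain of $F_j$, put
$$x_j=\chi(|\varphi_j|^2)\,\varphi_j^{N_j}\cdot(1,b).$$
This map takes values in the compact set
$$\mathcal C=\{(a,av):|a|\leq1,\ v\in\overline\B\}\subset\C^{1+d}.$$
The map $F_j$ is locally a branched covering. So its fibres have at most $m$ points even when counted with multiplicity. For $w\in M$, let $Z_j(w)\in\operatorname{Sym}^m\mathcal C$ be the unordered tuple of the points $x_j(z)$, $z\in F_j^{-1}(w)$, counted with multiplicity and completed by zeros.

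Write $F_{j*}h$ for the sum of a function $h$ over the fibres. Suppose that $h$ is continuous and vanishes outside $\gamma_j^{-1}(A)$. Since $F_j$ is proper on that set, $F_{j*}h$ is continuous on $M$, and it is plurisubharmonic if $h$ is.

We claim that $Z_j$ converges locally uniformly on $M_\infty$. Let $P$ be a homogeneous polynomial of degree $k\geq1$ on $\C^{1+d}$. For $p\in\C$ and $|v|<1/2$, consider
$$G_j(p,v)=\chi(|p|^2)^k\operatorname{Re}\big(p^{kN_j}P(1,v)\big),\qquad
V(p,v)=\big(|p|^2+|v|^2-\tfrac12\big)_+^2 .$$
Outside the shell $2/3\leq|p|^2\leq3/4$, the function $G_j$ is pluriharmonic. On the shell its $C^2$ norm tends to zero. The function $V$ is plurisubharmonic, and on the shell its Levi form is at least $\frac13$ times the identity. Hence $\pm G_j+\epsilon_jV$ are plurisubharmonic for some positive $\epsilon_j\to0$. Both $G_j$ and $V$ vanish for $|p|\leq1/2$, and $V\leq1$ for $|p|\leq1$.

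Now put
$$u_j=\operatorname{Re}\sum_{x\in Z_j}P(x)=F_{j*}G_j(\varphi_j,b),\qquad V_j=F_{j*}V(\varphi_j,b).$$
Then $\pm u_j+\epsilon_jV_j$ are plurisubharmonic and $0\leq V_j\leq m$. On a closed Euclidean ball in $M_\infty$, let $H_j$ be the harmonic function with the same boundary values as $u_j$. The maximum principle gives
$$|u_j-H_j|\leq m\epsilon_j.$$
The functions $H_j$ are uniformly bounded, so a subsequence of $u_j$ converges locally uniformly. Finitely many power sums embed the compact space $\operatorname{Sym}^m\mathcal C$ in a Euclidean space. This proves the claim.

Let $Z:M_\infty\to\operatorname{Sym}^m\mathcal C$ be the limit. It is continuous. Since $x_j(z)\in Z_j(F_j(z))$ and $x_j\to(1,b)$, we have
\begin{equation}\label{graph}
(1,b(z))\in Z(F(z)),\qquad z\in\T.
\end{equation}

\emph{Step 3: counting the points at infinity.} Define a continuous function $\sigma:\mathcal C\to[0,1]$ by $\sigma(a,av)=|a|e^{u(v)}$, where $u$ is the exhaustion of Section 2.3. Put $\delta_j=(3/4)^{N_j/2}$. For $k\geq1$, the function
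$$\big(|\varphi_j|^{kN_j}e^{k\,u\circ b}-\delta_j\big)_+$$
is plurisubharmonic, vanishes where $|\varphi_j|^2\leq3/4$, and differs from $\sigma(x_j)^k$ by at most $\delta_j$. Summing over the fibres and letting $j\to\infty$, we see that $\sum_{x\in Z(w)}\sigma(x)^k$ is plurisubharmonic on $M_\infty$. As $k\to\infty$, these functions decrease to
$$\nu(w)=\#\{x\in Z(w):\sigma(x)=1\}.$$
So $\nu$ is plurisubharmonic and takes finitely many values. It attains its maximum, and is therefore constant.

Suppose that $F$ is not proper. Then there are points $q_i$ leaving every compact subset of $\T$ with $F(q_i)\to w\in M_\infty$. By \eqref{graph}, the tuple $Z(F(q_i))$ contains $\nu$ points with $\sigma=1$ and the further point $(1,b(q_i))$. At this further point $\sigma$ is less than $1$ and tends to $1$. By continuity, $\nu(w)\geq\nu+1$, which is a contradiction.
\end{proof}

We will also need to know that a disc which enters a cap stays there in many directions.

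\begin{lemma}\label{stay}
Let $(U,\varphi)$ be a cap and $\iota:\D\to\Omega$ a holomorphic map with $|\varphi(\iota(0))|>r\geq1/2$. Let $D$ be the component of $\{|\varphi\circ\iota|>r\}$ containing $0$. Then, for a set of $\theta$ of positive measure, $D$ is full at $\theta$ and $|\varphi\circ\iota|$ has a nontangential limit greater than $r$ at $\theta$.
\end{lemma}

\begin{proof}
The function equal to $|\varphi\circ\iota|-r$ on $D$ and to $0$ elsewhere is bounded, subharmonic and positive at $0$. So its radial upper limit is positive on a set $E$ of positive measure. At almost every $\theta\in E$, the map $\iota$ has a nontangential limit, which lies in $\overline A\subset U$. Hence $\iota^{-1}(U)$ is full at these points, and $\varphi\circ\iota$ has a nontangential limit at almost all of them. This limit has modulus greater than $r$. Small truncated Stolz angles therefore lie in $\{|\varphi\circ\iota|>r\}$. They are connected and meet $D$, so they lie in $D$.
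\end{proof}

\section{The local Royden theorem}

\noindent We first show that the sheets of a proper map separate along typical rays.

\begin{lemma}\label{sep}
Let $M$ be $s$-squeezing and $F:\T\to M$ proper and holomorphic. There are $c>0$ and a family of Veech discs passing through a dense subset of $\T$ with the following property. For almost every ray $z_t$ from the centre of any of these discs, $F$ is injective on $B(z_t,ct)$ for all large $t$. Consequently, $\T$ is a limit of $M$.
\end{lemma}

\begin{proof}
The map $F$ is a branched covering of some finite degree $m$. Write the fibre through $z$, with multiplicity, as $z,z^{(2)},\dots,z^{(m)}$. For a generic linear functional $\ell$, the function
$$\Delta(z)=\prod_{i=2}^m\ell\big(b(z)-b(z^{(i)})\big)$$
is bounded, holomorphic and not identically zero. Take the Veech discs centred at points where $\Delta\neq0$. For almost every ray in such a disc, $\Delta(z_t)$ has a nonzero limit and the vertical foliation is arational, with support $\lambda$ say. For large $t$, the points $z_t^{(i)}$ then avoid a fixed neighbourhood of $\lambda$. By Lemma \ref{bers}(3),
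\begin{equation}\label{far}
K(z_t,z_t^{(i)})\geq t-C,\qquad 2\leq i\leq m.
\end{equation}

Next we claim that there is $\eta>0$ such that every lift of a path of length at most $\eta$ in $M$ stays within distance $1$ of its initial point $y$. Decreasing $s$, we may assume that $\T$ is also $s$-squeezing. The power sums of $\beta_y$ over the fibres of $F$ are holomorphic functions on $M$, bounded independently of $y$. So they are uniformly Lipschitz for $K_M$. If $\eta$ is small and $K_M(w,F(y))\leq\eta$, it follows that $\beta_y(F^{-1}(w))$ lies within $s/4m$ of $\beta_y(F^{-1}(F(y)))$. The latter set has at most $m$ points. By connectedness, $|\beta_y|\leq s/2$ along the lift, and the claim follows.

Suppose now that $x\neq x'$ lie in $B(z_t,r)$ and $F(x)=F(x')$. The image of the geodesic from $x$ to $z_t$ has length at most $r$. It has $m$ continuous lifts which enumerate the fibre, with multiplicity, at each time. Two of them start at $x$ and $x'$, and only one lift ends at $z_t$. By \eqref{far} and the claim,
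$$t-C\leq r+r/\eta+1.$$
This proves the injectivity statement.

Almost every ray returns to a thick set at arbitrarily large times. Rescale $F$ along such returns, using the trivial cap. The rescaling is proper by Theorem \ref{loc}, and then injective by Hurwitz's theorem. So it is a biholomorphism of $\T$ onto a limit of $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{targets}]
Suppose that there is a locally proper map to such a domain $M$. By Theorem \ref{loc} and Lemma \ref{sep}, $\T$ is a limit of $M$, provided that $|\varphi|\to1$ along some thick sequence. In fact, for every cap and every $o\in\T$,
\begin{equation}\label{orbit}
\sup\{|\varphi(z)|:z\in(\Mod\cdot o)\cap U\}=1.
\end{equation}
To see this, let $1/2\leq r<1$. Choose a lattice disc with $|\varphi(\iota(0))|>r$ and $\iota(\zeta)\in\Mod\cdot o$ for some $\zeta$. The orbit $\Gamma\zeta$ approaches every non-cusp point nontangentially. By Lemma \ref{stay}, it meets $\{|\varphi\circ\iota|>r\}$, which proves \eqref{orbit}.

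If $\Aut(M)$ is cocompact, every limit of $M$ is biholomorphic to $M$. But $\Aut(\T)$ is not cocompact. If $M$ is convex, its Carath\'eodory and Kobayashi distances agree by Lempert's theorem \cite{Le}. This property passes to limits by Lemma \ref{limit} and Montel's theorem, and it fails on $\T_{g,0}$ by \cite{Ma}.
\end{proof}

Let $\I$ be the countable, possibly empty, set of biholomorphisms $\T\to\T'$. Let $W\subset\T$ be a domain and $f:W\to\T'$ a holomorphic map. We call $z$ \emph{$\eta$-good} if $B(z,1)\subset W$ and $K(f,\Phi)<\eta$ on $B(z,1)$ for some $\Phi\in\I$.

\begin{lemma}\label{glue}
(1) If a rescaling of $f$ along $z_j$ is biholomorphic, then for each $\eta>0$ infinitely many $z_j$ are $\eta$-good.

(2) For each thick set $\Theta$ there is $\eta(\Theta)>0$ with the following property. Let $\iota$ be a lattice disc with $\iota(\D_0)\subset\Theta$, and let $D\subset\iota^{-1}(W)$ be a domain. Suppose that, for a set of $\theta$ of positive measure, $D$ is full at $\theta$ and a tail of $\iota\circ c_\theta$ consists of $\eta(\Theta)$-good points. Then $f\circ\iota=\Phi\circ\iota$ on $D$ for some $\Phi\in\I$.

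(3) If $f(z)\in\I\cdot z$ for all $z$ in a dense subset of a nonempty open set, then $f$ is the restriction of an element of $\I$.
\end{lemma}

\begin{proof}
(1) The limit of $(\T',f(z_j))$ has countable automorphism group, so it is not thin by Lemma \ref{thin}. Along a subsequence, $f(z_j)=\gamma_j'(y_j')$ with $\gamma_j'$ a mapping class and $y_j'$ convergent. Then $\gamma_j'^{-1}\circ f\circ\gamma_j$ subconverges to an element of $\I$.

(2) By proper discontinuity and compactness, there is $\eta=\eta(\Theta)$ such that, for $z\in\Theta$, only the identity of $\Aut(\T)$ moves all points of $B(z,1/2)$ by less than $2\eta$. So along a path of $\eta$-good points in $\Theta$, the approximating map $\Phi$ is unique and constant. Call it $\Phi_\theta$ on the tail of $\iota\circ c_\theta$. By Lemma \ref{detour}, for almost every such $\theta$ both $\iota$ and $\Phi_\theta^{-1}\circ f\circ\iota$ tend to $\lambda(\theta)$ along $c_\theta$. Consider the countably many bounded holomorphic maps
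$$H_\Phi=b\circ\Phi^{-1}\circ f\circ\iota-b\circ\iota:D\to\C^d,\qquad\Phi\in\I.$$
We have shown that $H_{\Phi_\theta}$ tends to zero along a sequence on the radius to $\theta$. By the theorems of Fatou and Privalov, some $H_\Phi$ vanishes identically.

(3) The analytic sets $\{f=\Phi\}$, $\Phi\in\I$, form a locally finite family in $W$. Their union is closed, so it contains an open set. Hence one of them has an interior point and equals $W$.
\end{proof}

\begin{prop}\label{global}
If $M$ is a limit of $\T'$, then every proper holomorphic map $F:\T\to M$ is biholomorphic.
\end{prop}

\begin{proof}
By Lemma \ref{sep}, $\T$ is a limit of $M$. Since $\Aut(\T)$ is countable, Lemma \ref{thin} shows that $M$ is not thin. So we may take $M=\T'$.

Let $\iota$ be one of the Veech discs of Lemma \ref{sep}. By Sullivan's logarithm law \cite{Su}, for almost every $\theta$, a crossing of a horodisc which begins at time $t$ has length $O(\log t)$. The corresponding detour stays within $O(\log t)$ of $z_t$. Therefore $F$ is injective on balls about the points of $\iota\circ c_\theta$ whose radii tend to infinity along the path. By Theorem \ref{loc} and Hurwitz's theorem, every sequence going to infinity along this path has a biholomorphic rescaling. By Lemma \ref{glue}(1), for each $\eta>0$ a tail of the path is $\eta$-good.

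Lemma \ref{glue}(2), with $D=\D$, now shows that $F$ agrees with an element of $\I$ on $\iota(\D)$. These discs pass through a dense set, so $F\in\I$ by Lemma \ref{glue}(3).
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{any}]
For Theorem \ref{main}, take the cap of Lemma \ref{cap}. For Theorem \ref{any}, shrink $U$ and take a power of the peak function; in this case use only cocompact lattice discs below.

Let $\Theta_k$ be the set of surfaces with systole at least $1/k$. Let $E_k$ be the union of the images of the lattice discs with $\iota(\D_0)\subset\Theta_k$, for some choice of $\D_0$. The sets $E_k$ are $\Mod$-invariant, and they cover $\T$ by Section 2.4(a). By Baire's theorem, some $E_k$ is dense in a neighbourhood of some point $o$. Fix this $k$ and put $\eta=\eta(\Theta_k)$.

There is $r\in[1/2,1)$ such that every $z\in\Theta_k$ with $|\varphi(z)|>r$ is $\eta$-good. Otherwise we could rescale $f$ along points of $\Theta_k$ which are not $\eta$-good and satisfy $|\varphi|\to1$. The rescaling is proper by Theorem \ref{loc}, hence biholomorphic by Proposition \ref{global}. This contradicts Lemma \ref{glue}(1).

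Let $z\in E_k$ with $|\varphi(z)|>r$, and choose a lattice disc with $\iota(0)=z$ and $\iota(\D_0)\subset\Theta_k$. Take the domain $D$ and the set of directions $\theta$ given by Lemma \ref{stay}. For almost all of these directions, $|\varphi|>r$ on a tail of $\iota\circ c_\theta$. In Theorem \ref{any} this holds because $c_\theta$ is the radius. In Theorem \ref{main} it holds by Lemma \ref{detour}, since $\varphi$ has a limit at $\lambda(\theta)$. So these tails are $\eta$-good, and Lemma \ref{glue}(2) gives $f(z)\in\I\cdot z$.

By \eqref{orbit}, there is $\gamma\in\Mod$ with $|\varphi(\gamma o)|>r$. The points $z$ just considered are dense near $\gamma o$. Lemma \ref{glue}(3) completes the proof.
\end{proof}

\section{Application}

\noindent In this section we prove Theorem \ref{qf}. Recall that $QF$ is biholomorphic to $\T(S)\times\T(\overline S)$. Mapping classes act diagonally, and orientation-reversing homeomorphisms interchange the two ends.

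Let $Q(X)$ be the space of projective structures on $X$, and $\B_X\subset Q(X)$ the Bers slice. Holonomy is injective on each $Q(X)$, and it is a local biholomorphism from the bundle of all projective structures to $\X$ \cite{He,Hu}. By Theorem \ref{elt}, it follows that near a point $(X,\lambda)$ the first coordinate of $QF$ extends to a holomorphic submersion $p$. The fibres of $p$ are open pieces of the spaces $Q(x)$.

Theorem \ref{main} will control the degenerating end. The next lemma controls the other one.

\begin{lemma}\label{cusp}
Let $c\in\partial\B_X$ be a maximal cusp, and let $\Psi$ be a holomorphic map from a neighbourhood of $c$ in $Q(X)$ to $\X$. Suppose that $\Psi(X,Y)=(h(Y),Y)$ for $(X,Y)\in\B_X$ near $c$, and that $h(Y)\to X'\in\T(S)$ as $(X,Y)\to c$. Then $X'=X$.
\end{lemma}

\begin{proof}
Let $\alpha_1,\dots,\alpha_d$ be the curves pinched at $c$, and let $\tau$ be the product of the Dehn twists about them. For any $x$ and $Y$ we have
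$$(x,\tau^jY)\to c_x,\qquad(\tau^{-j}x,Y)\to c^Y,$$
where $c_x$ and $c^Y$ are the maximal cusps for these curves with unpinched ends $x$ and $Y$. Indeed, the curves are parabolic in every limit \cite{KT}, and such a cusp is unique in its Bers slice \cite{KMS}. The limits are unchanged if $x$ is replaced by a sequence $x_j\to x$, since this amounts to quasiconformal conjugations with dilatation tending to $1$.

\emph{Step 1: coordinates.} Put $s_i=\operatorname{tr}^2\alpha_i-4$. For $s\in\C^d$ near $0$, deform each pair-of-pants subgroup of $c$ holomorphically so that it has the boundary traces prescribed by $s$. Deform the gluing elements holomorphically as well. Write the image of $\alpha_i$ as $\exp L_i(s)$, with $L_i$ holomorphic and $L_i(0)$ nilpotent. Multiplying the gluing element at $\alpha_i$ by $\exp(t_iL_i(s))$, we get a holomorphic family $\rho(s,t)\in\X$, $t\in\C^d$. With suitable signs,
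$$\tau\cdot\rho(s,t)=\rho(s,t+(1,\dots,1)).$$
The pants groups have trivial centralizers. So $\rho(s,t)=\rho(s,t')$ if and only if $\exp((t_i-t_i')L_i(s))=1$ in $PSL_2(\C)$ for all $i$. In particular, $t\mapsto\rho(0,t)$ is injective, and $\rho$ is injective near each point $(0,t)$. Since $\dim\X=2d$, the functions $(s,t)$ are local coordinates there.

Thrice-punctured sphere groups are rigid, and the centralizer of a parabolic element is its complex one-parameter group. Hence
$$c_x=\rho(0,a(x)),\qquad c^Y=\rho(0,a'(Y))$$
for unique $a(x),a'(Y)\in\C^d$. The maps $a$ and $a'$ are the Maskit embeddings. They are holomorphic, as the cusps are limits of normal families of holomorphic maps. They are injective, as each cusp determines its unpinched end. So they are biholomorphic onto open sets.

Use $(s,t)$ as coordinates on the bundle of projective structures near $c=c_X$. On $\{s=0\}$ the bundle projection is $a^{-1}$. Therefore $Q(X)$ is transverse to $\{s=0\}$, and $s$ is a coordinate system on $Q(X)$ at $c$. Since $\Psi(c)=c_{X'}$, there is a matrix $\Lambda$ with
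\begin{equation}\label{taylor}
s\circ\Psi=\Lambda s+O(|s|^2).
\end{equation}

\emph{Step 2: asymptotics of the traces.} Let $x_j\to x$. For large $j$ we can write
$$(x_j,\tau^jY)=\rho(s^j,t^j),\qquad(\tau^{-j}x_j,Y)=\rho(s^j,\tilde t^j),$$
with $s^j\to0$, $t^j\to a(x)$ and $\tilde t^j\to a'(Y)$. Fix $i$, and let $\pm\mu_j/2$ be the eigenvalues of $L_i(s^j)$. Then $s_i^j=4\sinh^2(\mu_j/2)$ and $0\neq\mu_j\to0$. The first group is the image of the second under $\tau^j$. Hence
$$(j+\omega_j)\mu_j=2\pi\sqrt{-1}\,k_j,\qquad\omega_j=\tilde t_i^j-t_i^j,$$
for some nonzero integer $k_j$.

The integers $k_j$ are bounded. Otherwise, along a subsequence, the numbers $T_j=2\pi\sqrt{-1}/\mu_j=(j+\omega_j)/k_j$ satisfy $|T_j|\to\infty$ and $\operatorname{Im}T_j\to0$. By Dirichlet's theorem there are nonzero integers $q_j,q_j'$ with $q_j-q_j'T_j\to0$. The image of $\alpha_i^{q_j}$ is then the nontrivial element $\exp((q_j-q_j'T_j)L_i(s^j))$, which tends to the identity. By J{\o}rgensen's inequality, this is impossible in a convergent sequence of discrete faithful representations.

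So, along a subsequence, there are nonzero integers $\kappa_1,\dots,\kappa_d$ such that
\begin{equation}\label{expansion}
s_i^j=-4\pi^2\kappa_i^2\Big(j^{-2}-2\big(a_i'(Y)-a_i(x)\big)j^{-3}\Big)+o(j^{-3}).
\end{equation}

\emph{Step 3: comparison.} Apply \eqref{expansion} to $(X,\tau^jY)$ and to its image under $\Psi$, along a common subsequence. The error term in \eqref{taylor} is $O(j^{-4})$. Comparing the coefficients of $j^{-3}$, we find that $w=a'(Y)$ satisfies
$$\kappa_i'^2\big(w_i-a_i(X')\big)=\sum_l\Lambda_{il}\,\kappa_l^2\big(w_l-a_l(X)\big),\qquad1\leq i\leq d,$$
for some nonzero integers $\kappa_l,\kappa_i'$ depending on $Y$. These countably many affine systems have solution sets covering the open image of $a'$. So one of the systems holds for all $w\in\C^d$. Taking $w=a(X)$ gives $a(X)=a(X')$, and hence $X=X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qf}]
We are free to compose $\psi$ on either side with homeomorphisms of $S$. On $QF\cap U$ write $\psi=(\psi_1,\psi_2)$.

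The space $QF$ is hyperconvex, so the proof of Lemma \ref{bers}(1) gives a point of $U\cap\partial QF$ without parabolics. By Theorem \ref{elt}, doubly degenerate points of this kind are limits of singly degenerate ones. So we may assume that $U$ contains a point $(X,\lambda)$. Applying Lemma \ref{bers}(1) in $Q(X)$ to the trace functions and to their compositions with $\psi$, we may also assume that $\psi(X,\lambda)$ has no parabolics. By Theorem \ref{elt} and Lemma \ref{bers}(2), there are arbitrarily small connected open neighbourhoods $V$ of $X$ and $W$ of $\lambda$ such that $V\times W$ is relatively compact in $U$.

Let $x\in V$ and $Y_j\to\lambda$. The Kobayashi distance in $QF$ between $\psi(x,Y_j)$ and $\psi(X,Y_j)$ is at most $K_V(x,X)$. If $\psi(X,\lambda)$ were doubly degenerate, Theorem \ref{elt} would give $\psi(x,\lambda)=\psi(X,\lambda)$, contradicting injectivity. So we may assume that $\psi(X,\lambda)=(X',\lambda')$ with $X'\in\T(S)$. The same distance bound then gives
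$$\psi(x,\lambda)=(h(x),\lambda'),$$
where $h$ is holomorphic and injective.

As $Y'\to\lambda'$, the maps $x'\mapsto p(\psi^{-1}(x',Y'))$ converge to $h^{-1}$ uniformly near $X'$. Hence they are injective on a fixed relatively compact neighbourhood $V'$ of $X'$, for all $Y'$ in a neighbourhood $W'$ of $\lambda'$. Shrink $V$ and $W$ so that $\psi(V\times W)\subset V'\times W'$.

Fix $x\in V$. We claim that $\psi_2(x,\cdot)$ is injective on $W$. Suppose that it takes the same value $Y'$ at $Y_1$ and $Y_2$. The injective map $p\circ\psi^{-1}(\cdot,Y')$ sends both $\psi_1(x,Y_1)$ and $\psi_1(x,Y_2)$ to $x$. Thus $\psi(x,Y_1)=\psi(x,Y_2)$, and $Y_1=Y_2$. Moreover, if $Y_j\in W$ diverges in Teichm\"uller space, then $\psi(x,Y_j)$ diverges in $QF$ while its first coordinate stays in $V'$. So $\psi_2(x,Y_j)$ diverges.

By Theorem \ref{main} and Royden's theorem, $\psi_2(x,\cdot)$ is a mapping class. By discreteness, its action does not depend on $x$. Composing $\psi$ with its inverse, we obtain
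$$\psi(x,Y)=(\psi_1(x,Y),Y)\quad\text{on }V\times W,$$
where $\psi_1=p\circ\psi$ is holomorphic on a full neighbourhood of $(X,\lambda)$ in $\X$.

For $x$ near $X$, Lemma \ref{cusp} shows that $\psi_1(c)=x$ at every maximal cusp $c\in\partial\B_x$ near $(x,\lambda)$. Maximal cusps are dense in $\partial\B_x$ \cite{Mc}, so $\psi_1=x$ on an open piece of $\partial\B_x$. By Lemma \ref{bers}(1), $\psi_1=x$ on a neighbourhood of $(x,\lambda)$ in $Q(x)$, and hence on $\{x\}\times W$. Thus $\psi$ is the identity on an open subset of the connected set $U$, and so on all of $U$.
\end{proof}

\end{document}
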